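\documentclass[11pt]{amsart}
\usepackage{fullpage, amssymb, mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\oX}{\overline X}
\newcommand{\tC}{\widetilde C}
\newcommand{\tM}{\widetilde M}
\newcommand{\tT}{\widetilde T}

\title[Compactifications of gravitational instantons]{Compactifications of gravitational instantons in every complex structure via torus fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

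A Calabi--Yau surface is a connected K\"ahler surface with a nonzero parallel holomorphic $2$-form. Yau's compactification conjecture \cite{yau} predicts that a complete Calabi--Yau manifold is Zariski open in a compact K\"ahler manifold. Some finiteness hypothesis is necessary, because there are examples of infinite topological type \cite{akl}. In this paper we prove the conjecture for surfaces of finite energy.

\begin{theorem}[see Sec. \ref{sec:proj}]\label{thm:main}
Every complete noncompact Calabi--Yau surface $X$ with $\int_X|\mathrm{Rm}|^2<\infty$ is biholomorphic to a quasi-projective surface.
\end{theorem}

The Riemannian manifolds underlying these surfaces are the \emph{gravitational instantons}. Each carries a $2$-sphere of compatible complex structures. Sun and Zhang \cite{sz} showed that a nonflat gravitational instanton has type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$. Combined with \cite{cc1,cc3,cv,cjl,hsvz}, their work shows that \emph{some} complex structure in the sphere can be compactified. For the last four types these compactifications use special complex structures, of which there are only countably many in each sphere. In Theorem \ref{thm:main} the complex structure is given, so we must treat all the others. We also identify the boundary.

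\begin{theorem}[see Sec. \ref{sec:proj}]\label{thm:boundary}
Let $X$ be a nonflat gravitational instanton of type ALG, ALG$^*$, ALH or ALH$^*$, and let $J$ be any compatible complex structure. Then $(X,J)\cong\oX\setminus D$ for a smooth projective rational surface $\oX$ and a curve $D$, which can be chosen as follows.
\begin{itemize}
\item Suppose $X$ is ALG or ALG$^*$, and $J$ is not one of the two elliptically fibered structures $\pm I$ of Theorem \ref{thm:known}. Then $D$ is an anticanonical cycle of rational curves, and $\oX\setminus D$ is the minimal resolution of an affine surface.
\item Suppose $X$ is ALH$^*$ of degree $b$. For $J$ outside one great circle, $\oX$ is a weak del Pezzo surface of degree $b$ and $D$ is a smooth anticanonical curve. For $J$ on this circle, $D$ is an anticanonical cycle of rational curves.
\item Suppose $X$ is ALH. Then $\oX$ is a blowup of $\bP^2$ at nine (possibly infinitely near) points and $D$ is a smooth anticanonical curve.
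\end{itemize}
\end{theorem}

\subsection{Connection to nine point blowups}
In the ALH case the compactification depends on the choice of a circle in the $3$-torus at infinity. The construction does not use the metric, and varying the circle gives a result about rational surfaces.

\begin{theorem}[see Sec. \ref{sec:nine}]\label{thm:nine}
Let $Y$ be a smooth projective rational surface with $K_Y^2=0$ and let $D\in|-K_Y|$ be smooth. There are infinitely many pairs $(Y_n,D_n)$ of the same kind such that the surfaces $Y_n\setminus D_n$ are all biholomorphic to $Y\setminus D$, but are pairwise nonisomorphic as algebraic varieties.
\end{theorem}

No Diophantine condition is imposed on the normal bundle of $D$.

\subsection{Further discussion}
We do not look for global holomorphic functions on $X$, since there may be no nonconstant ones. We compactify the \emph{model} of the end, and then correct its holomorphic coordinates near each boundary point separately. This is possible when the error decreases faster than every power of the logarithmic coordinates (Theorem \ref{thm:extend}). The corrected charts glue by Riemann's extension theorem, so no small divisor problem arises.

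For ALG and ALG$^*$ instantons the error may decay very slowly. However, the slowly decaying part is invariant along the fibers of the model elliptic fibration. In Proposition \ref{prop:average} we absorb it by changing the affine structure on the base.

\subsection{Related work}
We rely on the classification results recalled in Section \ref{sec:inst}. In particular, the ALE and ALF cases of Theorem \ref{thm:main} follow from \cite{kro,min,cc2} and are not new. Hein \cite{hein} constructed instantons of the other four types on complements of fibers in rational elliptic surfaces.

The closest predecessor of Theorem \ref{thm:extend} is the compactification of complex product cylinders by Haskins, Hein and Nordstr\"om \cite{hhn}. Weighted $L^2$ estimates are used for compactification problems in \cite{li,hsvz}. The coordinates \eqref{eq:gmn} are the semi-flat coordinates of Gaiotto, Moore and Neitzke \cite{gmn}, and the gluing in Lemma \ref{lem:toric} is standard in toric geometry (compare \cite{ghk}).

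For an instanton that is known to be a moduli space of Higgs bundles or monopoles, algebraic descriptions of its complex structures come from correspondences such as \cite{bb,moc}. Biholomorphisms as in Theorem \ref{thm:nine} are expected from the monodromy theory of elliptic difference equations of Krichever and Rains \cite{kri,rains}. For Diophantine normal bundles they can also be obtained from Arnold's linearization theorem, which underlies the gluing construction of \cite{ku}.

\subsection{Remaining questions}
Our argument needs the asymptotic models. It says nothing about Yau's conjecture for surfaces of finite topological type and infinite energy, or in higher dimension.

\section{Gravitational instantons}\label{sec:inst}

\begin{definition}
A \textbf{gravitational instanton} is a complete connected noncompact hyperk\"ahler $4$-manifold $(X,g,\omega_1,\omega_2,\omega_3)$ with $\int_X|\mathrm{Rm}|^2<\infty$.
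\end{definition}

The compatible complex structures correspond to the nonzero forms $\Omega=\sum c_j\omega_j$ with $\sum c_j^2=0$, up to scale. Here $\Omega$ is the holomorphic volume form, and a $1$-form $\alpha$ has type $(1,0)$ exactly when $\alpha\wedge\Omega=0$. Since $(X,-J)$ is the complex conjugate of $(X,J)$, we may always replace $J$ by $-J$.

\subsection{The ALG and ALG$^*$ models}\label{sec:algmodel}
Let $a$ range over the universal cover of $\{|a|>R\}\subset\C$ with $R$ large, and let $\theta\in(\R/2\pi\Z)^2$. Given $\tau_0\in\C$ and an integer $\nu\ge0$, put
\[
\tau=\tau_0+\tfrac{i\nu}{\pi}\log a,\qquad V=\im\tau,\qquad Z_1=a,\qquad Z_2=\bigl(\tau-\tfrac{i\nu}{\pi}\bigr)a.
\]
Then $dZ_2=\tau\,da$. With $\eta=d\theta_2-\tau\,d\theta_1$, the hyperk\"ahler structure is
\[
g^0=V|da|^2+V^{-1}|\eta|^2,\qquad \omega_I=\tfrac i2V\,da\wedge d\bar a+d\theta_1\wedge d\theta_2,\qquad \Omega_I=da\wedge\eta.
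\]
The model is the quotient by a map $\gamma$ which increases $\arg a$ by $2\pi\beta$ and satisfies $\gamma^*Z=MZ$ and $\gamma^*\theta=M\theta$, where $M\in\SL_2(\Z)$. There are two cases.
\begin{itemize}
\item \textbf{ALG}: here $\nu=0$, $\im\tau_0>0$, $0<\beta<1$, and $e^{2\pi i\beta}$ preserves $\Z+\Z\tau_0$. The eigenvalues of $M$ are $e^{\pm2\pi i\beta}$.
\item \textbf{ALG$^*$}: here $\nu>0$, $\beta=1/2$ and $M=\left(\begin{smallmatrix}-1&0\\ \nu&-1\end{smallmatrix}\right)$.
\end{itemize}
In both cases $M$ has no positive real eigenvalue.

\subsection{The ALH and ALH$^*$ models}\label{sec:alhmodel}
The \textbf{ALH} model is the flat product of a half line and a $3$-torus.

For the \textbf{ALH$^*$} model of degree $b\ge1$, take a lattice $L\subset\R^2$ and put $\kappa=2\pi b/\mathrm{area}(\R^2/L)$. The model is a circle bundle over $(\R^2/L)\times(R,\infty)$. In coordinates $(p_1,p_2,z)$ on the base and $\theta\in\R/2\pi\Z$ on the fiber,
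\[
g^0=V(dp_1^2+dp_2^2+dz^2)+V^{-1}\Theta^2,\qquad V=\kappa z,\qquad\Theta=d\theta+\kappa p_1dp_2.
\]
An element $\lambda\in L$ acts by $p\mapsto p+\lambda$ and $\theta\mapsto\theta-\kappa\lambda_1p_2+\mathrm{const}$. Complex structures correspond to unit vectors $n\in\R^3$. If $(\xi_1,\xi_2,\xi_3)$ are oriented orthonormal linear coordinates with $n=\partial/\partial\xi_3$, the holomorphic volume form is
\begin{equation}\label{eq:gh}
\Omega_0=dx\wedge(V\,d\xi_3+i\Theta),\qquad x=\xi_1+i\xi_2.
\end{equation}

\subsection{Classification}
We use the following two results.

\begin{theorem}[\cite{sz}, with \cite{cc1,cc3,cv,cvz}]\label{thm:class}
A nonflat gravitational instanton $X$ is ALE, ALF, or asymptotic to one of the four models above in the following sense. After scaling the metric and rotating the triple, the complement of a compact subset of $X$ is identified by a diffeomorphism with the end of the model, and for some $\epsilon>0$ and all $k\ge0$,
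\[
|\nabla^k(\omega_j-\omega_j^0)|=
\begin{cases}
O(r^{-\epsilon-k})&\text{for ALG and ALG}^*,\\
O(e^{-\epsilon r})&\text{for ALH},\\
O(e^{-\epsilon z})&\text{for ALH}^*.
\end{cases}
\]
Here the triple $\omega_j^0$, the norm, the connection and the distance function $r$ are those of the model. (In the last case $z$ is comparable to $r^{2/3}$.)
\end{theorem}

\begin{theorem}\label{thm:known}
Let $X$ be a nonflat gravitational instanton.
\begin{enumerate}
\item \cite{kro,min,cc2} If $X$ is ALE or ALF, then in every compatible complex structure it is the minimal resolution of an affine surface.
\item \cite{cc1,cc3,cv,cjl,hsvz} Otherwise, in at least one compatible complex structure $X$ is the complement of a fiber in a rational elliptic surface. The fiber is smooth for ALH and of type $\mathrm I_b$ for ALH$^*$. For ALG and ALG$^*$ this holds for the complex structure $I$ whose volume form is asymptotic to $\Omega_I$.
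\end{enumerate}
\end{theorem}

The components of a fiber are linearly independent in homology, so $b_1(X)=0$ in case (2). The Euler number $e(X)$ is $12$ for ALH and $12-b$ for ALH$^*$.

\section{Extending complex structures across a divisor}

We need H\"ormander's estimate in the following form.

\begin{theorem}[{\cite[Ch. VIII, \S6]{dem}}]\label{thm:hormander}
Let $W$ be a Stein surface with a nowhere vanishing holomorphic $2$-form $\Omega$, and let $\varphi$ be smooth and strictly plurisubharmonic. For every smooth $\bar\partial$-closed $(0,1)$-form $\alpha$ there is a smooth $u$ with $\bar\partial u=\alpha$ and
\[
\int_W|u|^2e^{-\varphi}\,\Omega\wedge\bar\Omega\le\int_W|\alpha|^2_{i\partial\bar\partial\varphi}\,e^{-\varphi}\,\Omega\wedge\bar\Omega,
\]
provided the right hand side is finite.
\end{theorem}

Let $Y$ be a complex surface and $D\subset Y$ a normal crossing divisor. Take coordinates centered at a point of $D$ with $D=\{z_1\cdots z_k=0\}$, where $k=1$ or $2$. The associated \emph{logarithmic coordinates} are
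\[
f_j=-\log z_j\in\C/2\pi i\Z\quad(j\le k),\qquad f_j=z_j\quad(j>k).
\]
Write $s_j=\re f_j$ for $j\le k$, and $s=\sum_{j\le k}s_j$. Thus $s\to\infty$ as one approaches $D$.

\begin{definition}
A tensor on $Y\setminus D$ is \textbf{rapidly decreasing} if every point of $D$ has such a chart in which the coefficients of the tensor, and all their partial derivatives with respect to $\re f_j$ and $\im f_j$, are $O(s^{-N})$ for every $N$.
\end{definition}

\begin{theorem}\label{thm:extend}
Let $\Omega_0$ be a nowhere vanishing section of $K_Y+D$. Let $J$ be a second complex structure on $Y\setminus D$, with a holomorphic volume form $\Omega$ such that $\Omega-\Omega_0$ is rapidly decreasing. Then $J$ extends to a complex structure on the topological manifold $Y$. For this structure $D$ is a normal crossing divisor, its components keep their complex structures, and $\Omega$ has simple poles along $D$.
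\end{theorem}

\begin{proof}
Fix a chart as in the definition. If $k=1$, rescale $z_2$ so that the chart includes the range $|z_2|\le2$. We measure tensors with the Euclidean metric of the logarithmic coordinates. The coefficient of $\Omega_0$ with respect to $df_1\wedge df_2$ is bounded away from zero and has bounded derivatives of all orders. Since $J$ depends smoothly on $\Omega$, the tensor $J-J_0$ is rapidly decreasing, where $J_0$ is the original complex structure.

\emph{Step 1: a Stein domain.} For large $R$ put
\[
\varphi=\sum_{j\le k}\frac R{s_j}+\sum_{j>k}|f_j|^2,\qquad W=\{s_j>0\text{ for }j\le k,\ \varphi<1\}.
\]
On $W$ we have $s_j>R$, and the first two derivatives of $\varphi$ are bounded independently of $R$. The Levi form of $\varphi$ for $J_0$ is diagonal with entries $R/(2s_j^3)$ and $1$, so it is at least $\frac12s^{-3}$. The Levi form for $J$ differs from it by $O(s^{-4})$, with a constant independent of $R$. For large $R$ it is therefore at least $\frac14s^{-3}$.

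In the same way $\chi=\sum_{j\le k}s_j^2+\sum_{j>k}|f_j|^2$ is strictly $J$-plurisubharmonic on $W$ for large $R$. Hence $\chi-\log(1-\varphi)$ is a strictly plurisubharmonic exhaustion, and $(W,J)$ is Stein.

\emph{Step 2: holomorphic coordinates.} The forms $\alpha_j=\bar\partial_Jf_j$ are single valued, $\bar\partial_J$-closed and rapidly decreasing. The function $\varphi$ is bounded, and $|\alpha_j|^2_{i\partial\bar\partial\varphi}=O(s^3|\alpha_j|^2)$ is integrable. Theorem \ref{thm:hormander} gives $u_j\in L^2(W)$ with $\bar\partial_Ju_j=-\alpha_j$. So $F_j=f_j+u_j$ is $J$-holomorphic.

Let $W'$ be the set where $s_j>R'$ for $j\le k$ and $|f_j|<1/2$ for $j>k$, with $R'\ge8R$. The ball $B_q$ of radius $1/10$ about any $q\in W'$ lies in $W$. On these balls $J$ is uniformly close to $J_0$, with uniformly bounded derivatives. Interior elliptic estimates give
\[
|u_j(q)|+|du_j(q)|\le C\bigl(\|u_j\|_{L^2(B_q)}+\|\alpha_j\|_{C^2(B_q)}\bigr).
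\]
Thus $u_j\to0$ and $du_j\to0$ uniformly on $W'$ as $s\to\infty$.

Increase $R'$ so that $dF$ is within $1/2$ of the identity on $W'$. The preimage of $W'$ in $\C^2$ is convex, so the lift of $F$ is injective there. It commutes with the translations by $2\pi i\Z^k$, so $F$ is injective on $W'$.

\emph{Step 3: gluing.} Put $z_j'=z_je^{-u_j}$ for $j\le k$ and $z_j'=z_j+u_j$ for $j>k$. We have $W'=P\setminus D$ for a polydisc $P$. Since $u\to0$ at $D$, the map $z'$ extends continuously to $P$, and it equals $z$ on $D$. It sends $W'$ injectively into $\{z_1'\cdots z_k'\ne0\}$. So it is injective on $P$, and by invariance of domain it is a homeomorphism onto an open subset of $\C^2$.

Take these charts at all points of $D$, together with the $J$-holomorphic charts of $Y\setminus D$. The transition maps are continuous, and holomorphic off the coordinate axes. By Riemann's extension theorem they are holomorphic. Finally, $\Omega/(dF_1\wedge dF_2)$ is holomorphic off $D$ and bounded above and away from zero near $D$. It therefore extends to a unit, so $\Omega$ has simple poles.
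\end{proof}

\begin{definition}\label{def:good}
Let $X$ be a complex surface with a holomorphic volume form $\Omega$. A \textbf{boundary model} for $X$ consists of a triple $(Y,D,\Omega_0)$ as in Theorem \ref{thm:extend}, with $D$ compact, and a diffeomorphism between the end of $X$ and a punctured neighborhood of $D$. We require that going to infinity in $X$ corresponds to approaching $D$, and that $\Omega-\Omega_0$ is rapidly decreasing.
\end{definition}

By Theorem \ref{thm:extend}, a boundary model gives a compact complex surface $\oX=X\cup D$ with $D\in|-K_{\oX}|$. The intersection numbers of the components of $D$ are topological, so they are the same in $\oX$ as in $Y$.

\section{Toric ends}

Let $\tC$ be either the universal cover of $\R^2\setminus\{0\}$ or the half plane $\{y_1>0\}$. Its rays are parametrized by a line. A \emph{sector} is the union of a compact interval of rays.

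\begin{definition}
Let $\tM$ be an automorphism of $\tC$ which covers some $M\in\SL_2(\Z)$ and fixes no ray, and let $t_0\in\R^2$. Give $\tT=\tC\times(\R/2\pi\Z)^2$ the local holomorphic coordinates $f=y+it$. The quotient $T$ of $\tT$ by $\gamma(y,t)=(\tM y,Mt+t_0)$ is a torus bundle over the annulus $\tC/\langle\tM\rangle$. We call its end $|y|\to\infty$ a \textbf{toric end}. It carries the volume form $\Omega_0=df_1\wedge df_2$.
\end{definition}

\begin{lemma}\label{lem:toric}
A toric end is a punctured neighborhood of a compact cycle of rational curves $D$ in a complex surface $Y$, and $\Omega_0$ trivializes $K_Y+D$. A tensor is rapidly decreasing if, over every sector, all derivatives of its coefficients in $(y,t)$ are $O(|y|^{-N})$ for all $N$.
\end{lemma}

\begin{proof}
Choose a rational ray $\rho$, and subdivide the sector between $\rho$ and $\tM\rho$ into at least three unimodular cones. Translating by powers of $\tM$ gives a subdivision $(\sigma_i)_{i\in\Z}$ of $\tC$.

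Take integral coordinates in which $\sigma_i$ is the positive quadrant, and put $z_j=e^{-f_j}$. These functions identify the part of $\tT$ over a small conical neighborhood of $\sigma_i$ with the complement of the axes in
\[
U_i=\{|z_1||z_2|^\delta<1,\ |z_2||z_1|^\delta<1\}\subset\C^2,\qquad0<\delta\ll1.
\]
Attach the $U_i$ to $\tT$, gluing $U_i$ to $U_{i+1}$ by the usual monomial map. Then $U_i\cup U_{i+1}$ is open in a toric surface, and $U_i\cap U_j=\emptyset$ for $|i-j|\ge2$. The result is thus a Hausdorff complex surface containing an infinite chain of rational curves. The map $\gamma$ extends and shifts the $U_i$, so it acts freely and properly discontinuously. Let $(Y,D)$ be the quotient.

The points over $\sigma_i$ lie in the closed unit bidisc, and for these points $|y|\to\infty$ is equivalent to $z_1z_2\to0$. Hence approaching $D$ is the same as going to infinity in the end. Near a point of $D$ the vector $y$ stays in a sector, $s$ is comparable to $|y|$, and we may take affine functions of $f$ as logarithmic coordinates. The remaining assertions follow.
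\end{proof}

We will use the next observation twice.

\begin{lemma}\label{lem:annulus}
Let $h:S^1\times[0,\infty)\to S^1\times\R$ be a local diffeomorphism which is an isomorphism on $\pi_1$, and whose second component tends to $+\infty$ at infinity. Then $h$ restricts to a diffeomorphism between neighborhoods of the ends at $+\infty$.
\end{lemma}

\begin{proof}
Let $A=S^1\times(c,\infty)$, with $c$ so large that $A$ misses $h(S^1\times\{0\})$. Then $h^{-1}(A)\to A$ is a proper local diffeomorphism, hence a finite covering. Every component of $h^{-1}(A)$ surjects onto $A$, so it is unbounded. But $h^{-1}(A)$ contains a connected neighborhood of infinity, so it is connected. The covering is surjective on $\pi_1$, hence has degree one.
\end{proof}

\begin{prop}\label{prop:average}
Suppose that $1$ is not an eigenvalue of $M$. Let $\Omega$ be a closed complex $2$-form on a toric end with $\Omega\wedge\Omega=0$. Assume that for some $0<\epsilon<1$ and all $k\ge0$,
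\begin{equation}\label{eq:slow}
|\partial^k(\Omega-df_1\wedge df_2)|=O(|y|^{-\epsilon-k})
\end{equation}
over every sector. Then there is a diffeomorphism onto a toric end with the same $\tC$ and $\tM$, and with coordinates $f'$, such that $\Omega-df_1'\wedge df_2'$ is rapidly decreasing.
\end{prop}

\begin{proof}
We work on $\tT$, over a simply connected $\tM$-invariant region $U\subset\tC$ which covers a neighborhood of the end. Let $\Omega^\flat$ be the average of $\Omega$ over the torus. It is closed and $\gamma$-invariant, and it satisfies \eqref{eq:slow}. For every $N$, a function of mean zero on the torus is bounded by a constant times the supremum of its derivatives of order $N$. So \eqref{eq:slow} implies that $\Omega-\Omega^\flat$ and all its derivatives are $O(|y|^{-N})$ over sectors, for all $N$.

Put
\[
\beta_1=i\,\iota_{\partial/\partial t_2}\Omega^\flat,\qquad\beta_2=-i\,\iota_{\partial/\partial t_1}\Omega^\flat.
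\]
The same formulas applied to $\Omega_0$ give $df_1$ and $df_2$. The forms $\beta_j$ are torus invariant, and they are closed by Cartan's formula. So their $dt$-coefficients are constant. Letting $|y|\to\infty$ shows that these coefficients agree with those of $df_j$. Thus $\beta_j-df_j$ is pulled back from $U$, and we can write
\[
\beta_j=df_j',\qquad f_j'=f_j+w_j(y),\qquad|\partial^kw_j|=O(|y|^{1-\epsilon-k}).
\]
Since $\gamma$ preserves $\Omega^\flat$, the forms $\beta_j$ transform under $\gamma$ as the $df_j$ do. Hence $\gamma^*f'=Mf'+c$ for some $c\in\C^2$. As $1-M$ is invertible, we can add a constant to $w$ to arrange that $c=0$.

The map $y\mapsto y+\re w(y)$ is now $\tM$-equivariant. It moves $y$ by $o(|y|)$, and its derivative tends to the identity. By Lemma \ref{lem:annulus} it induces a diffeomorphism between neighborhoods of the end of $\tC/\langle\tM\rangle$. So $f'$ gives a diffeomorphism onto a toric end. This map and its inverse have bounded derivatives of every positive order over sectors.

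By construction, the contraction of $\Omega^\flat-df_1'\wedge df_2'$ with each $\partial/\partial t_j$ vanishes. This form therefore equals $h(y)\,dy_1\wedge dy_2$ for some function $h$. We obtain
\[
-2h\,dy_1\wedge dy_2\wedge dt_1\wedge dt_2=\Omega^\flat\wedge\Omega^\flat=(\Omega^\flat-\Omega)\wedge(\Omega^\flat+\Omega).
\]
Hence $h$ and all its derivatives are $O(|y|^{-N})$ for all $N$. The same then holds for $\Omega-df_1'\wedge df_2'$, and Lemma \ref{lem:toric} applies.
\end{proof}

\section{Boundary models for gravitational instantons}

\subsection{Types ALG and ALG$^*$}

\begin{prop}\label{prop:alg}
Let $X$ be ALG or ALG$^*$ and let $J\ne\pm I$. Then $(X,J)$ has a boundary model in which $D$ is a cycle of rational curves supporting a divisor of positive self-intersection.
\end{prop}

\begin{proof}
Up to scale, the volume form $\Omega$ of $J$ is asymptotic to $\Omega_I+2i\zeta\omega_I+\zeta^2\bar\Omega_I$ for some $\zeta\in\C^*$. Define
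\begin{equation}\label{eq:gmn}
f_j=y_j+it_j=\tfrac12\bigl(\zeta^{-1}Z_j+\zeta\bar Z_j\bigr)+i\theta_j.
\end{equation}
Then $\gamma^*f=Mf$. Using $dZ_2=\tau\,da$ we compute
\[
-2i\zeta\,df_1\wedge df_2=\Omega_I+2i\zeta\omega_I+\zeta^2\bar\Omega_I.
\]
We rescale $\Omega$ so that it is asymptotic to $df_1\wedge df_2$.

\emph{The model is a toric end.} Put $c=(\zeta^{-1}+\bar\zeta)/2\ne0$ and $\tau^\sharp=\tau-i\nu/\pi$. Then $y_j=\re(cZ_j)$, and so
\begin{equation}\label{eq:y}
y=\begin{pmatrix}1&0\\ \re\tau^\sharp&-\im\tau^\sharp\end{pmatrix}\begin{pmatrix}\re(ca)\\ \im(ca)\end{pmatrix},\qquad da=\frac{dy_2-\bar\tau\,dy_1}{icV}.
\end{equation}
For large $|a|$ we have $\im\tau^\sharp>0$. Thus $a\mapsto y$ is a local diffeomorphism to $\R^2\setminus\{0\}$. It lifts to the universal cover $\tC$, and the lift intertwines $\gamma$ with a lift $\tM$ of $M$. Since $M$ has no positive eigenvalue, $\tM$ fixes no ray.

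The triangular form of the matrix shows that $\arg y+\arg(ca)$ is bounded. So sectors correspond to regions where $\arg a$ is bounded. On such a region
\[
C^{-1}|a|\le|y|\le C|a|\log|a|.
\]
By Lemma \ref{lem:annulus}, the functions $f_j$ identify the end of the model with a toric end.

\emph{The estimate \eqref{eq:slow} holds.} By \eqref{eq:gmn} and \eqref{eq:y}, the coefficients of $g^0$ in the coordinates $(y,t)$ are polynomials in $\tau$, $\bar\tau$ and $V^{-1}$. The determinant of $g^0$ is constant, because $df_1\wedge df_2$ is parallel. We have $d\tau=\frac{i\nu}{\pi}\,da/a$. It follows inductively from \eqref{eq:y} that, over a sector, the derivatives of order $k\ge0$ of $g^0$ and its inverse are $O(|y|^{-k}\log^{C_k}|y|)$. Moreover $r\ge C^{-1}|a|$. Theorem \ref{thm:class} therefore gives
\[
|\partial^k(\Omega-df_1\wedge df_2)|=O\bigl(|y|^{-\epsilon-k}\log^{C_k'}|y|\bigr).
\]
This is \eqref{eq:slow} with a smaller $\epsilon$. Proposition \ref{prop:average} and Lemma \ref{lem:toric} now give a boundary model.

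\emph{Positivity.} Let $v_i$ be the primitive generators of the rays in the subdivision, and $D_i$ the corresponding curves. As on a toric surface, $v_{i-1}+v_{i+1}=-(D_i^2)v_i$. In the ALG case $M$ has finite order; let $\|\cdot\|$ be an invariant Euclidean norm. In the ALG$^*$ case use the invariant seminorm $\|y\|=|y_1|$, and include a ray with $y_1=0$ in the subdivision.

Put $A=\sum\|v_i\|D_i$, summed over the components of $D$. Then
\[
A\cdot D_i\ge\|v_{i-1}\|+\|v_{i+1}\|-\|v_{i-1}+v_{i+1}\|\ge0.
\]
The last inequality is strict for every $i$ in the ALG case, and for the ray with $y_1=0$ in the ALG$^*$ case. For such an $i$ and small $\delta>0$ we get $(A+\delta D_i)^2>0$. Approximate by a rational divisor and clear denominators.
\end{proof}

\subsection{Type ALH$^*$}
We call a unit vector $n$ \emph{horizontal} if $dz(n)=0$. These vectors form the great circle in Theorem \ref{thm:boundary}.

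\begin{prop}\label{prop:alhstar}
Let $X$ be ALH$^*$ and let $J$ correspond to $n$. Then $(X,J)$ has a boundary model. The curve $D$ is smooth elliptic if $n$ is not horizontal, and is a cycle of rational curves if $n$ is horizontal.
\end{prop}

\begin{proof}
\emph{Case 1: $n$ is not horizontal.} Replacing $J$ by $-J$, assume that $m=dz(n)>0$. The form $\alpha=V\,d\xi_3+i\kappa p_1dp_2$ on $\R^3$ has linear coefficients. Since \eqref{eq:gh} is closed, $dx\wedge d\alpha=0$. So $d\alpha=d\ell\wedge dx$ for a complex valued linear function $\ell$, and $\alpha-\ell\,dx=dQ$ for a quadratic polynomial $Q$. With $f=Q+i\theta$ we have $\Omega_0=dx\wedge df$. In particular $x$ and $f$ are holomorphic for the model structure.

The function $s=\re f$ satisfies $\partial s/\partial\xi_3=V>0$. For $x$ in a bounded set,
\[
z=m\xi_3+O(1),\qquad s=\tfrac12\kappa m\,\xi_3^2+O(\xi_3).
\]
So over a disc in the $x$-plane, $(x,e^{-f})$ identifies the region $z\gg0$ with a punctured neighborhood of $\{e^{-f}=0\}$.

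Because $n$ is not horizontal, $x(L)$ is a lattice in $\C$. An element of $L$ translates $x$ and preserves $dx\wedge df$, so it changes $f$ by a holomorphic function of $x$. The end of the model is therefore a punctured neighborhood of the zero section $D$ of a line bundle over $\C/x(L)$, with fiber coordinate $e^{-f}$.

Over a disc, the coefficients of $g^0$ and its inverse in the coordinates $(x,f)$ grow at most polynomially in $s$, as do all their derivatives. The error in Theorem \ref{thm:class} is $O(e^{-\epsilon'\sqrt s})$. Hence $\Omega-\Omega_0$ is rapidly decreasing.

\emph{Case 2: $n$ is horizontal.} Rotate the $p$-plane and change the gauge so that $n=\partial/\partial p_2$, with $\Theta$ still of the form given in Section \ref{sec:alhmodel}. Taking $(\xi_1,\xi_2,\xi_3)=(z,p_1,p_2)$ in \eqref{eq:gh} gives
\[
\Omega_0=dx\wedge df,\qquad x=z+ip_1,\qquad f=\kappa xp_2+i\theta.
\]
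These functions identify the universal cover of the model with $\{\re x>R\}\times\C$. The deck group is generated by $f\mapsto f+2\pi i$ and by maps
\[
(x,f)\mapsto(x+i\lambda_1,\ f+\kappa\lambda_2x+\mathrm{const}),\qquad\lambda\in L.
\]
Choose a positively oriented basis $\lambda,\mu$ of $L$ with $\lambda_1>0$, choose lifts to the deck group, and put
\[
f_1=\frac{2\pi}{\lambda_1}x+c_1,\qquad f_2=f+\frac{i\kappa\lambda_2}{2\lambda_1}x^2+c_2x.
\]
Then $\lambda$ sends $f_1$ to $f_1+2\pi i$ and changes $f_2$ by a constant. We choose $c_2$ to make this constant zero. Since $\kappa(\lambda_1\mu_2-\lambda_2\mu_1)=2\pi b$, we can then choose $c_1$ so that $\mu$ acts by
\[
(f_1,f_2)\mapsto(f_1+2\pi i\mu_1/\lambda_1,\ f_2+bf_1).
\]
So the model is a toric end with $\tC=\{y_1>0\}$ and $M=\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$, and $\Omega_0$ is a constant multiple of $df_1\wedge df_2$.

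Over a sector, $|y|$ is comparable to $z$. The change of variables between $(p,z,\theta)$ and $(y,t)$ is polynomial in one direction. In the other direction it is rational, with only powers of $z$ as denominators. By periodicity we may take $t$ bounded. So passing from covariant to partial derivatives costs only powers of $|y|$, and the error $O(e^{-\epsilon z})$ is rapidly decreasing by Lemma \ref{lem:toric}.
\end{proof}

\subsection{Type ALH}
In any compatible complex structure, the ALH model is $\{\ell>0\}\subset\C^2/\Lambda$. Here $\ell$ is a nonzero real linear function and $\Lambda$ is a lattice in $\ker\ell\cong\R^3$. The form $\Omega_0$ has constant coefficients.

\begin{definition}
A primitive vector $\lambda\in\Lambda$ is \textbf{admissible} if $\ell(i\lambda)\ne0$.
\end{definition}

Admissible vectors exist, because $\ker\ell$ is not a complex subspace.

\begin{prop}\label{prop:alh}
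Let $X$ be a complex surface with a holomorphic volume form $\Omega$. Suppose the end of $X$ is identified with $\{\ell>0\}\subset\C^2/\Lambda$ so that $\Omega-\Omega_0$ and all its derivatives are $O(e^{-\epsilon\ell})$. Then for every admissible $\lambda$, the surface $X$ has a boundary model whose divisor is the elliptic curve
\[
E_\lambda=\C/\Omega_0(\lambda,\Lambda).
\]
Infinitely many isomorphism classes occur among the curves $E_\lambda$.
\end{prop}

\begin{proof}
After changing the sign of $\lambda$ if necessary, there is a complex linear function $f$ with $f(\lambda)=2\pi i$ whose real part is a positive multiple of $\ell$. Put $x=\Omega_0(\lambda,\cdot)$. Then $\Omega_0$ is a constant multiple of $dx\wedge df$. The kernel of $x$ on $\ker\ell$ is $\C\lambda\cap\ker\ell=\R\lambda$, so $x(\Lambda)$ is a lattice in $\C$. Also $f(\Lambda)\subset i\R$.

Thus $(x,e^{-f})$ identifies $\C^2/\Lambda$ with the complement of the zero section in a flat unitary line bundle over $E_\lambda$. The logarithmic coordinates $(x,f)$ are linear, and $s$ is proportional to $\ell$. So $\Omega-\Omega_0$ is rapidly decreasing.

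For the last claim, extend $\lambda$ to a basis $\lambda,\mu,\mu'$ of $\Lambda$. For large $n$ the vector $n\lambda+\mu$ is admissible, and the lattice of $E_{n\lambda+\mu}$ is generated by
\[
\Omega_0(\lambda,\mu)\qquad\text{and}\qquad n\,\Omega_0(\lambda,\mu')+\Omega_0(\mu,\mu').
\]
The numbers $\Omega_0(\lambda,\mu)$ and $\Omega_0(\lambda,\mu')$ are independent over $\R$. So the imaginary part of the ratio of the two generators is unbounded, and hence so is the $j$-invariant.
\end{proof}

\section{Projectivity of the compactifications}\label{sec:proj}

\begin{lemma}\label{lem:rational}
Let $\oX$ be a connected compact complex surface and $D\in|-K_{\oX}|$ a nonzero divisor with $b_1(\oX\setminus D)=0$. Then $\oX$ is projective and rational. If $D$ is a smooth elliptic curve, then $D^2=12-e(\oX\setminus D)$.
\end{lemma}

\begin{proof}
The map $\pi_1(\oX\setminus D)\to\pi_1(\oX)$ is surjective, so $b_1(\oX)=0$. All plurigenera vanish, since $-K_{\oX}$ is effective and nonzero. A compact complex surface with even $b_1$ and $p_g=0$ is projective, and a projective surface with $q=P_2=0$ is rational \cite[Ch. IV and VI]{bhpv}. The last assertion is Noether's formula together with $e(D)=0$.
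\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
For ALG and ALG$^*$ with $J=\pm I$, the compactification is given by Theorem \ref{thm:known}(2). In all other cases, Propositions \ref{prop:alg}, \ref{prop:alhstar} and \ref{prop:alh} give a boundary model with $D$ of the stated shape. Theorem \ref{thm:extend} gives a compact surface $\oX=X\cup D$ with $D$ anticanonical. Since $b_1(X)=0$, it is projective and rational by Lemma \ref{lem:rational}.

For ALG and ALG$^*$, the cycle $D$ supports a divisor of positive self-intersection. The complement of such an anticanonical cycle in a rational surface is the minimal resolution of an affine surface \cite[Lemma 6.9]{ghk}.

For ALH$^*$ with $n$ not horizontal, Lemma \ref{lem:rational} gives $D^2=b$. As $D$ is irreducible, $-K_{\oX}$ is nef and big.

For ALH we get $D^2=0$, so $-K_{\oX}$ is nef and $\oX$ has Picard number $10$. By adjunction it has no curve of self-intersection less than $-2$. Such a rational surface is a blowup of $\bP^2$ at nine points.
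\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The K\"ahler form and the real and imaginary parts of the suitably scaled parallel $2$-form make $X$ a gravitational instanton, and the given complex structure is compatible. If $X$ is not flat, the result follows from Theorems \ref{thm:class}, \ref{thm:known}(1) and \ref{thm:boundary}.

If $X$ is flat, it is the quotient of $\C^2$ by a freely acting discrete group of isometries with linear parts in $\mathrm{SU}(2)$. An isometry of this kind with nontrivial linear part has a fixed point. Hence $X=\C^2/\Lambda$ for a discrete group of translations of rank at most $3$. In rank at most $2$ we get $\C^2$, $\C\times\C^*$, $(\C^*)^2$, or the product of $\C$ with an elliptic curve. In rank $3$, the proof of Proposition \ref{prop:alh} shows that $X$ is the complement of the zero section in a line bundle over an elliptic curve. All of these are quasi-projective.
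\end{proof}

\section{Algebraic structures on nine point blowups}\label{sec:nine}

\begin{proof}[Proof of Theorem \ref{thm:nine}]
The curve $D$ is elliptic and its normal bundle $N$ has degree zero, so $N$ is unitary flat. Let $x$ be a flat coordinate on $D$ and $w=e^{-f}$ a flat fiber coordinate. The complement of the zero section of $N$ has the form $\C^2/\Lambda$ considered above, with $\ell=\re f$. Let $\Omega$ be the $2$-form on $Y$ with a simple pole along $D$ and the same residue as $\Omega_0=dx\wedge df$.

Choose a $C^\infty$ tubular neighborhood map $\Phi$ from $N$ to $Y$ which induces the identity on $D$ and on $N$. Near a point of $D$, choose holomorphic coordinates $(\hat x,\hat w)$ on $Y$ which induce $(x,w)$, and put $\hat f=-\log\hat w$. Then
\[
\Phi^*\hat x=x+O(|w|),\qquad\Phi^*\hat w=w+O(|w|^2),\qquad\Omega=(1+O(\hat w))\,d\hat x\wedge d\hat f,
\]
with smooth error terms. By Taylor's formula, $\Phi^*\hat x-x$ and $\Phi^*\hat f-f$ are $O(e^{-\ell})$, together with all their derivatives in the coordinates $(x,f)$. The same is therefore true of $\Phi^*\Omega-\Omega_0$.

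Proposition \ref{prop:alh} and Theorem \ref{thm:extend} now give compactifications $(Y_n,D_n)$ of the complex manifold $Y\setminus D$ by pairwise nonisomorphic anticanonical elliptic curves. We have $b_1(Y\setminus D)=0$ and $e(Y\setminus D)=12$. By Lemma \ref{lem:rational}, each $Y_n$ is projective and rational with $K_{Y_n}^2=0$.

An algebraic isomorphism $Y_m\setminus D_m\cong Y_n\setminus D_n$ is a birational map $Y_m\dashrightarrow Y_n$. A birational map of smooth projective surfaces contracts only rational curves, so this one induces an isomorphism $D_m\cong D_n$. Hence $m=n$.
\end{proof}

\end{document}
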